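\documentclass[11pt,a4paper]{article}
\usepackage{amsthm,amsmath,amssymb}
\newcommand{\ep}{\epsilon}
\newcommand{\exc}{\mathrm{exc}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\base}{\mathrm{base}}
\newcommand{\best}{\mathrm{best}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}
\title{A Treewidth Dichotomy for Distance-Constrained Vehicle Routing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In {\sc Distance-Constrained Vehicle Routing}, a set of clients must be visited by as few tours as possible, each passing through a depot and having length at most $D$. Trees admit a 2-approximation, and it is a long-standing question whether general graphs admit a constant factor. We show that the answer is negative already for planar graphs. In edge-weighted grids, every constant factor is NP-hard to achieve, and a factor of $(\log n)^{\beta}$, for some $\beta>0$, cannot be achieved in quasi-polynomial time unless NP has quasi-polynomial-time algorithms. We complement this with a quasi-polynomial-time $(2+\ep)$-approximation for graphs of bounded treewidth that never exceeds the distance bound. Under the same assumption on NP, this classifies all minor-closed graph classes: a constant factor is achievable in quasi-polynomial time exactly when the class has bounded treewidth.
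\end{abstract}

\section{Introduction}\label{sec:intro}

A vehicle's range is often a hard limit, set by a battery or by the length of a shift. {\sc Distance-Constrained Vehicle Routing} (DVRP) asks how many vehicles are then needed. Given a graph with edge lengths, a depot, a set of clients and a bound $D$, the task is to visit all clients with the fewest tours of length at most $D$.

For trees, Becker and Paul~\cite{bp} showed that the optimum number of vehicles can be matched if tours may have length $(1+\ep)D$, and Nagarajan and Ravi~\cite{nr} gave a 2-approximation that respects the bound. In general graphs the best published ratios are roughly logarithmic, and Friggstad and Swamy~\cite{fs} describe a constant factor as a long-standing open problem. Planar graphs are a natural place to look for one, since several other routing problems have approximation schemes there.

\subsection{Main Contributions}

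Our main result rules out a constant factor, even for planar graphs. We write QP for the class of problems solvable in quasi-polynomial time.

\begin{theorem}\label{thm:hard}
For every constant $\alpha$, it is NP-hard to approximate DVRP within a factor of $\alpha$ in planar grid graphs with positive integer edge lengths. Moreover, there is a constant $\beta>0$ such that, unless $\mathrm{NP}\subseteq\mathrm{QP}$, no quasi-polynomial-time algorithm achieves a factor of $(\log n)^{\beta}$ in such grids with $n$ vertices.
\end{theorem}

We then show that large grids are the only obstruction.

\begin{theorem}\label{thm:tw}
For every fixed $w$ and $\ep>0$, there is a quasi-polynomial-time algorithm that, given an instance of DVRP of treewidth at most $w$, finds a solution with at most $2+\ep$ times the optimum number of tours, each of length at most $D$.
\end{theorem}

A minor-closed class of unbounded treewidth contains every planar grid~\cite{rs}, so the two theorems combine into a dichotomy.

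\begin{theorem}\label{thm:dichotomy}
Assume $\mathrm{NP}\not\subseteq\mathrm{QP}$. DVRP on a minor-closed class of graphs has a quasi-polynomial-time constant-factor approximation if and only if the class has bounded treewidth.
\end{theorem}

The hardness proof rests on the fact that identical vehicles do not behave identically. A vehicle that must travel far from the depot can afford only tiny detours on the way, while one that turns back early can afford large ones. We use this to simulate a fleet with many classes of mobility. In a grid, such a vehicle can do little more than sweep a rectangle, so the difficulty is to encode an arbitrary constraint graph with rectangles. We do this by placing a pseudorandom relation between the digits of the two coordinates.

The algorithm must round lengths without breaking the bound $D$. It measures each partial tour against the shortest one with the same boundary behavior, and rounds only the difference. Duplicating a few random tours at each level of a decomposition then leaves few distinct rounded values.

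Edge lengths are written in binary throughout. The hard instances use exponentially large lengths, and we make no hardness claim for polynomially bounded ones. We also do not know whether the algorithm can be made polynomial.

\subsection{Related Work}

For general metrics, Nagarajan and Ravi~\cite{nr} gave $O(\log n)$- and $O(\log D)$-approximations, as well as an $O(\log (1/\ep))$-approximation with tours of length $(1+\ep)D$. Friggstad and Swamy~\cite{fs} improved the second ratio to $O(\log D/\log\log D)$. A ratio below 2 is NP-hard, because deciding whether one tour suffices is the traveling salesman problem. We know of no published superconstant lower bound, even for general metrics.

For trees, a ratio below $3/2$ is NP-hard~\cite{nr}, and Dufay, Mathieu and Zhou~\cite{dmz} achieve about $1.691+\ep$ in time polynomial in $n$ and $D$. We know of no earlier constant ratio for bounded treewidth.

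{\sc Capacitated Vehicle Routing} behaves quite differently. With unit demands it has polynomial-time approximation schemes in trees~\cite{mz}, in the Euclidean setting~\cite{fgmrs} and, for bounded capacity, in planar graphs~\cite{bks}. Jayaprakash and Salavatipour~\cite{js} gave a quasi-polynomial-time scheme for bounded treewidth.

Several of our ingredients come from earlier work. Expressing a {\sc Label Cover} constraint by a family of covering constraints is due to Lund and Yannakakis~\cite{ly}. Rectangles defined by digit prefixes appear in the $\ep$-net lower bounds of Pach and Tardos~\cite{pt}. Server classes with widely separated costs underlie the integrality gaps of Gupta, Kumar and Panigrahi~\cite{gkp} for weighted $k$-server. In the algorithm, splitting a tour according to its regret follows~\cite{fs}, and paying for bin-packing-style grouping with sampled extra tours follows~\cite{js}.

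\section{Preliminaries}\label{sec:prelim}

An instance of DVRP consists of an undirected graph $G$ with $n$ vertices and nonnegative integer edge lengths $\ell$, a depot $r$, a set of client vertices, and an integer $D\geq1$. A \emph{tour} is a closed walk through $r$, and it is \emph{feasible} if its length is at most $D$. Let $OPT$ be the least number of feasible tours that visit all clients, and let $d(v)$ be the distance from $r$ to $v$. Quasi-polynomial time means time $2^{(\log N)^{O(1)}}$ on inputs of $N$ bits. We write $[q]=\{1,\dots,q\}$.

A {\sc Label Cover} instance consists of a simple bipartite graph with sides $U$ and $V$, a label set $\mathbb{Z}_L$, and a map $\pi_{uv}:\mathbb{Z}_L\to\mathbb{Z}_L$ for each edge $uv$ with $u\in U$. A labeling of the vertices \emph{satisfies} $uv$ if $\pi_{uv}$ maps the label of $u$ to the label of $v$. The \emph{value} of the instance is the largest fraction of edges that one labeling satisfies. The instance is \emph{regular} if vertices on the same side have the same degree. We use the following consequence of the PCP theorem~\cite{almss} and parallel repetition~\cite{raz}; see~\cite{feige} for regularity.

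\begin{theorem}\label{thm:lc}
There is a constant $\gamma>0$ such that, for every integer $k\geq1$, a {\sc 3SAT} formula of size $N$ can be transformed in time $N^{O(k)}$ into a regular {\sc Label Cover} instance with $L=7^k$. Its value is $1$ if the formula is satisfiable, and at most $2^{-\gamma k}$ otherwise.
\end{theorem}

\section{Reduction Overview}\label{sec:overview}

The reduction passes through an intermediate problem. Picture vehicles that serve requests on a line over time, and that come in $q$ classes. A vehicle of class $c$ moves freely within an interval of the line, but may change intervals only at certain moments. Later classes have shorter intervals and fewer chances to change them. In exchange, they have more vehicles.

\subsection{Covering by Boxes}

An instance of {\sc Box Cover} consists of the following.
\begin{itemize}
\item Finite linearly ordered sets $X$ of \emph{positions} and $Y$ of \emph{times}, and a set $R\subseteq X\times Y$ of \emph{requests}.
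\item For each \emph{class} $c\in[q]$, a partition of $X$ into intervals called \emph{$c$-cells} and a partition of $Y$ into intervals called \emph{$c$-periods}. Every $(c+1)$-cell lies in a $c$-cell, and every $c$-period lies in a $(c+1)$-period.
\item Positive integer \emph{budgets} $b_1,\dots,b_q\leq|X|$ with $b_{c+1}\geq2b_c$.
\end{itemize}
A \emph{$c$-box} is the product of a $c$-cell and a $c$-period. A \emph{$K$-cover} chooses, for each class $c$, at most $Kb_c$ of the $c$-boxes in each $c$-period, so that every request lies in a chosen box.

Section~\ref{sec:box} shows that {\sc Box Cover} remains hard when the budgets may be greatly exceeded. Section~\ref{sec:grid} simulates it by identical vehicles in a grid.

\subsection{Mixing Lemma}

For a prime $p$, let $\Omega=\mathbb{F}_p^2$. Call $s=(s',s'')$ and $t=(t',t'')$ \emph{adjacent} if $s''+t''=s't'$. Each element is adjacent to exactly $p$ elements. Adjacent pairs are therefore rare, but a standard argument shows that product sets cannot tell them from random pairs.

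\begin{lemma}\label{lem:mix}
For all $A,A'\subseteq\Omega$, the probability that a uniformly random adjacent pair lies in $A\times A'$ is within $p^{-1/2}$ of the probability that a uniformly random pair does.
\end{lemma}
\begin{proof}
Let $M$ be the adjacency matrix, which is symmetric with row sums $p$. Two distinct elements have one common neighbor if their first coordinates differ, and none otherwise. Hence $M^2=pI+J-J'$, where $J$ is the all-ones matrix and $J'$ is block diagonal with all-ones blocks. Since $J'$ is positive semidefinite, $M$ has norm at most $\sqrt p$ on the vectors orthogonal to the all-ones vector. It follows that
\[
\Bigl|\mathbf 1_A^{\top}M\mathbf 1_{A'}-\frac{|A||A'|}{p}\Bigr|\leq\sqrt{p\,|A||A'|}\leq p^{5/2}.
\]
Dividing by $p^3$, the number of adjacent pairs, gives the claim.
\end{proof}

\section{Hardness of {\sc Box Cover}}\label{sec:box}

\begin{theorem}\label{thm:box}
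A regular {\sc Label Cover} instance $I$ with $L$ labels can be transformed, in time $|I|^{O(1)}2^{O(L^2)}$, into a {\sc Box Cover} instance with the following properties. If $I$ has value $1$, there is a $1$-cover. If $I$ has value at most $1/(64K^2)$, there is no $K$-cover.
\end{theorem}

\subsection{Construction}

Let $q=2L$, and take a prime $p$ with $q^24^{q+3}<p\leq 2q^24^{q+3}$. Positions and times are the tuples
\[
x=(\sigma,s_1,\dots,s_L,u,s_{L+1},\dots,s_q),\qquad
y=(t_q,\dots,t_{L+1},v,t_L,\dots,t_1),
\]
ordered lexicographically. Here $u\in U$ and $v\in V$, the \emph{shift} $\sigma$ ranges over $\mathbb{Z}_L$, and the \emph{digits} $s_c,t_c$ range over $\Omega$. A $c$-cell consists of the positions that agree on all entries up to and including $s_c$. A $c$-period consists of the times that agree on all entries up to and including $t_c$. These partitions are nested as required.

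At a point $(x,y)$, the \emph{owner} of class $c$ is $v$ if $c\leq L$, and $u$ otherwise. The $c$-box containing the point is then specified by exactly the following data:
\begin{equation}\label{eq:view}
\sigma,\qquad s_1,\dots,s_c,\qquad t_c,\dots,t_q,\qquad\text{the owner of $c$}.
\end{equation}
Thus class $c$ sees both $s_c$ and $t_c$, and every other class sees just one of them. We call class $c$, and its box, \emph{active} at the point if $s_c$ and $t_c$ are adjacent.

Class $c$ \emph{represents} the label $c+\sigma \bmod L$ of its owner. For a fixed shift, each label of $u$ and each label of $v$ is represented by exactly one class. Let $uv$ be an edge. A set $S\subseteq[q]$ is \emph{sufficient} for $(\sigma,u,v)$ if, for every $a\in\mathbb{Z}_L$, it contains the class representing label $a$ of $u$ or the class representing label $\pi_{uv}(a)$ of $v$. Supersets of sufficient sets are sufficient. A point is a request if $uv$ is an edge and the set of active classes is sufficient.

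Finally, set $b_c=p^{2c-1}$ for $c\leq L$ and $b_c=|U|p^{2c-1}$ for $c>L$. Each $c$-period has exactly $Lp\,b_c$ boxes of class $c$, of which $Lb_c$ are active. Since $p=2^{O(L)}$, the construction takes the claimed time.

\subsection{Analysis}

Theorem~\ref{thm:box} follows from the next two lemmas.

\begin{lemma}\label{lem:boxyes}
If $I$ has value $1$, there is a $1$-cover.
\end{lemma}
\begin{proof}
Fix a labeling that satisfies every edge. Choose each active $c$-box in which $c$ represents the label given to its owner. By~\eqref{eq:view}, this is a property of the box.

Fix a $c$-period. For $c\leq L$ the period determines the owner, and for $c>L$ there are $|U|$ possible owners. For each owner, exactly one shift works. There are $p^{2(c-1)}$ choices of $s_1,\dots,s_{c-1}$ and $p$ choices of $s_c$. So exactly $b_c$ boxes are chosen.

At a request, let $a$ be the label of $u$, so that $\pi_{uv}(a)$ is the label of $v$. By sufficiency, one of these two labels is represented by an active class, and the box of that class is chosen.
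\end{proof}

\begin{lemma}\label{lem:boxno}
If $I$ has value at most $1/(64K^2)$, there is no $K$-cover.
\end{lemma}
\begin{proof}
A random labeling shows that the value is at least $1/L$, so $K\leq L$. Consider any choice of at most $Kb_c$ boxes of class $c$ per $c$-period. Say that $c$ \emph{covers} a point if the $c$-box containing it is chosen. We will find a request that no class covers.

For $S\subseteq[q]$, define a distribution $\mu_S$ on points by the following independent choices. The shift and the edge $uv$ are uniform. The pair $(s_c,t_c)$ is a uniform adjacent pair if $c\in S$, and a uniform pair otherwise. Each single digit is uniform, and by regularity so is each owner. By~\eqref{eq:view}, the $c$-box of the point is uniform among the active $c$-boxes if $c\in S$, and among all $c$-boxes otherwise. Therefore
\begin{equation}\label{eq:cover}
\Pr_{\mu_S}[\,c\text{ covers}\,]\leq
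\begin{cases}K/L&\text{if }c\in S,\\ K/(Lp)&\text{if }c\notin S.\end{cases}
\end{equation}

We begin with $\mu_{[q]}$, under which every class is active. Let the \emph{list} of $u$ be the set of labels represented by covering classes $c>L$, and define the list of $v$ likewise from the classes $c\leq L$. By~\eqref{eq:cover}, each list has expected size at most $K$. With probability at least $1/2$, both have size at most $4K$.

Once the shift and all digits are fixed, the list of $u$ depends only on $u$ and the list of $v$ only on $v$. Call an edge \emph{consistent} if some $a$ in the list of $u$ has $\pi_{uv}(a)$ in the list of $v$. Picking a random label from each nonempty list satisfies a consistent edge with lists of size at most $4K$ with probability at least $1/(16K^2)$. By the bound on the value, at most a quarter of the edges are of this kind. So under $\mu_{[q]}$, with probability at least $1/4$ the edge is not consistent. In that case the classes that do not cover the point form a sufficient set.

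There are only $2^q$ sets of classes. Hence for some fixed $S\subseteq[q]$, the event
\[
\mathcal E=\{\,S\text{ is sufficient for }(\sigma,u,v)\text{, and no class in $S$ covers the point}\,\}
\]
has probability at least $2^{-q-2}$ under $\mu_{[q]}$.

We now pass from $\mu_{[q]}$ to $\mu_S$ by changing the distribution of one pair $(s_c,t_c)$ with $c\notin S$ at a time. Condition on everything except this pair. Sufficiency of $S$ does not depend on the pair. By~\eqref{eq:view}, whether a class $c'\in S$ covers depends only on $s_c$ if $c'>c$, and only on $t_c$ if $c'<c$. So $\mathcal E$ is a product set in $(s_c,t_c)$, and by Lemma~\ref{lem:mix} each step changes its probability by at most $p^{-1/2}$.

Under $\mu_S$, by~\eqref{eq:cover}, some class outside $S$ covers with probability at most $q/p$. The probability that $\mathcal E$ holds and no class at all covers is thus at least
\[
2^{-q-2}-\frac{q}{\sqrt p}-\frac qp>0,
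\]
by the choice of $p$. At such a point every class of the sufficient set $S$ is active, so the point is an uncovered request.
\end{proof}

\section{{\sc Distance-Constrained Vehicle Routing} in Grids}\label{sec:grid}

\begin{theorem}\label{thm:grid}
Given a {\sc Box Cover} instance and an integer $\Delta\geq1$, one can construct, in time polynomial in $|X|$, $|Y|$ and $\Delta$, a DVRP instance on a grid and an integer $m$ with the following properties. If there is a $1$-cover, then $OPT\leq2m/\Delta$. If there is no $4\Delta$-cover, then $OPT\geq m$.
\end{theorem}

\subsection{Construction}

The grid contains $m$ copies of the {\sc Box Cover} instance, one below another, at geometrically decreasing scales. The class of a vehicle in one copy will be determined by how many further copies it reaches. Set
\[
\rho_0=0,\quad \rho_c=\Delta(b_1+\dots+b_c),\quad m=\rho_q,\quad h=2|Y|,\quad Z=2mh|X|,
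\]
and define the scales $\omega_j=(5hZ)^{2m+1-j}$ for $j\in[2m+1]$. Note that $\rho_c\leq2\Delta b_c$.

The grid has one column for each position, in order. Its rows form $m$ consecutive \emph{bands} of $h$ rows each. A band contains, for each time $y$ in order, a \emph{transfer row} followed by a \emph{request row}. In every band, the vertex in column $x$ of the request row of $y$ is a client if $(x,y)\in R$. The depot is the first vertex of the top row.

Number the rows of a band from $0$ to $h-1$, and give row $i$ of band $j$ the \emph{slack} $(4h-2i)\omega_j$. A vertical edge has length half the difference between the slacks of its two rows. This is $\omega_j$ inside band $j$, and it is $(h+1)\omega_j-2h\omega_{j+1}\geq\omega_j$ between bands $j$ and $j+1$. Let $D=4h\omega_1$, the slack of the top row.

Each horizontal edge has a \emph{grade}. In the transfer row of $y$, it is the largest $c$ such that $y$ is the first time of a $c$-period. In a request row, it is the largest $c$ such that the two columns lie in the same $c$-cell. The grade is $0$ if there is no such $c$. Because the partitions are nested, an edge has grade at least $c$ exactly when its condition holds for $c$. A horizontal edge of grade $g$ in band $j$ has length
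\begin{equation}\label{eq:horizontal}
5h\,\omega_{j+\rho_g+1}=\omega_{j+\rho_g}/Z.
\end{equation}
Since $m\leq2\Delta|X|$, the grid has polynomial size, and its lengths are positive integers with polynomially many bits.

A tour \emph{ends} in the band that contains its lowest row. It crosses each gap between consecutive rows above that row at least twice, and two crossings of each gap cost $D$ minus the slack of the lowest row. Call the remaining length of the tour its \emph{waste}. The waste consists of all horizontal steps and all further vertical crossings. A tour is feasible if and only if its waste is at most the slack of its lowest row. In particular, each client can be reached by a feasible tour that changes columns only in the first row of the client's band.

\subsection{Analysis}

Theorem~\ref{thm:grid} follows from the next two lemmas.

\begin{lemma}\label{lem:gridyes}
If there is a $1$-cover, then $OPT\leq2m/\Delta$.
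\end{lemma}
\begin{proof}
Use one vehicle for each $e\in\{\Delta,2\Delta,\dots,2m\}$. Vehicle $e$ descends to the last row of band $\min\{e,m\}$ and then retraces its path. In band $j$, give it class $c$ if $\rho_{c-1}<e-j\leq\rho_c$. This range of values $e$ lies in $[2m]$ and has length $\Delta b_c$, so exactly $b_c$ vehicles have class $c$. In a band where it has no class, a vehicle goes straight down.

In each $c$-period of each band, assign the chosen $c$-boxes to distinct vehicles of class $c$. In the first transfer row of the period, such a vehicle moves to one end of its cell. In each request row of the period, it walks to the opposite end of the cell. It makes no other horizontal moves. This visits every client.

All edges used in this way by a vehicle of class $c$ have grade $g\geq c$. Then $j+\rho_g\geq e$, so by~\eqref{eq:horizontal} they have length at most $\omega_e/Z$. Each horizontal edge is used at most once on the way down, so the tour has at most $Z$ horizontal steps. Its waste is at most $\omega_e$, which is less than the slack of its lowest row.
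\end{proof}

\begin{lemma}\label{lem:gridno}
If $OPT<m$, then there is a $4\Delta$-cover.
\end{lemma}
\begin{proof}
Fix a solution with fewer than $m$ tours. We claim that there is a band $j\in[m]$ such that
\begin{equation}\label{eq:quiet}
\text{for every $i\geq0$, at most $i$ tours end in bands $j,\dots,j+i$.}
\end{equation}
Otherwise every $j\in[m]$ begins an interval of integers in which at least as many tours end as the interval has elements. Starting from $1$ and laying such intervals end to end, we cover $[m]$ with disjoint intervals and count at least $m$ tours. This is a contradiction.

Fix such a band $j$. Taking $i=0$ shows that no tour ends there. So a tour that visits band $j$ ends in a band $e$ with $0<e-j<m=\rho_q$. Give it the class $c$ with $\rho_{c-1}<e-j\leq\rho_c$. By~\eqref{eq:quiet}, at most $\rho_c\leq2\Delta b_c$ tours have class $c$.

Consider one of them. Its waste is at most $4h\omega_e$. Every vertical edge incident to band $j$ has length at least $\omega_j>4h\omega_e$, so the tour crosses each of the corresponding gaps exactly twice. It therefore passes through band $j$ once downward and once upward, and neither pass reverses its vertical direction. Also, by~\eqref{eq:horizontal}, an edge of band $j$ with grade less than $c$ has length at least
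\[
5h\,\omega_{j+\rho_{c-1}+1}\geq5h\,\omega_e,
\]
so the tour uses no such edge.

Between the first and last request rows of a $c$-period, every horizontal edge joining different $c$-cells has grade less than $c$. Over these rows, each pass thus stays in one $c$-cell. Choose the corresponding $c$-box, for each pass and each $c$-period. At most $4\Delta b_c$ boxes are chosen per $c$-period. They cover all requests, since the tours visit all clients of band $j$.
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Given a formula of size $N$, apply Theorems~\ref{thm:lc}, \ref{thm:box} and~\ref{thm:grid} in turn, with $\Delta=\lfloor2^{\gamma k/2}/32\rfloor$ and $K=4\Delta$. Then $2^{-\gamma k}\leq1/(64K^2)$. We obtain a grid with $OPT\leq2m/\Delta$ if the formula is satisfiable, and with $OPT\geq m$ otherwise. Any approximation ratio below $\Delta/2$ therefore decides satisfiability. The reduction takes time $N^{O(k)}2^{O(49^k)}$.

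For a large enough constant $k$, this time is polynomial and $\Delta/2>\alpha$. For $k=\lfloor\log_{49}\log N\rfloor$, the time and the number $n$ of vertices are at most $N^{O(\log\log N)}$, while $\Delta=(\log N)^{\Omega(1)}$. Hence $\Delta/2>(\log n)^\beta$ for some constant $\beta>0$ and all large $N$.
\end{proof}

\section{Graphs of Bounded Treewidth}\label{sec:tw}

This section proves Theorem~\ref{thm:tw}. Assume $\ep\leq1$, and let hidden constants depend on $w$. No feasible tour visits a vertex with $d(v)>D/2$, so we delete such vertices. If one of them is a client, the instance is infeasible. After doubling $D$ and all lengths, $D/2$ is an integer.

Form a graph $G^+$ as follows. Add a \emph{sink} $z$, joined to each vertex $v$ of $G$ by a \emph{sink edge} of length $D/2-d(v)$. Then attach a new leaf to each client by a \emph{service edge} of length zero. The treewidth remains bounded.

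A \emph{route} is a connected multiset $P$ of edges of $G^+$ that touches $r$, has even degrees, has at most two copies of any edge, and contains exactly one sink edge, taken twice. Its \emph{allowance} $a(P)$ is the length of that sink edge, and its \emph{excess} is $\exc(P)=\ell(P)-D$. The shortest route has length exactly $D$. Deleting the sink and service edges from $P$ leaves a tour of length $D+\exc(P)-2a(P)$. This tour is feasible if $\exc(P)\leq2a(P)$. We call $P$ \emph{safe} if $\exc(P)\leq a(P)$, which leaves room for rounding.

\subsection{Structure Theorem}

\begin{lemma}\label{lem:safe}
Some collection of at most $2\,OPT$ safe routes contains every service edge.
\end{lemma}
\begin{proof}
Let $v_0,\dots,v_k$ be a tour of an optimal solution, and let $v_j$ maximize $d$ on it. Define the \emph{regret} of a step before $v_j$ as its length minus the increase in $d$. Define the regret of a step after $v_j$ as its length minus the decrease in $d$. Regrets are nonnegative, and they sum to at most $D-2d(v_j)$. We can therefore delete one step so that the remaining prefix and suffix each have regret at most $D/2-d(v_j)$. (A tour with no steps is left as it is.)

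Close the prefix $v_0,\dots,v_i$ with a shortest path to $r$, and let $v=v_{\min\{i,j\}}$. The length of this closed walk is $2d(v)$ plus the regret of the prefix. Add two copies of the sink edge at $v$ and of the service edges of the visited clients. Remove pairs of copies of any edge used more than twice. The result is a route of excess at most $D/2-d(v_j)\leq D/2-d(v)$, so it is safe. The suffix is symmetric.
\end{proof}

\paragraph{Clusters.}
For a graph of bounded treewidth, a rooted binary tree decomposition of bounded width and depth $O(\log n)$ can be found in polynomial time~\cite{bod,bh}. Assign each edge of $G^+$ to a bag containing its ends. At each bag, merge its edges and the edge sets of its child subtrees one at a time. This gives a binary hierarchy of $O(n)$ edge sets, called \emph{clusters}. Its leaves are single edges, of height $0$, and its root is the set of all edges, of height $H=O(\log n)$.

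The \emph{boundary} of a cluster $C$ consists of $r$, $z$, and the vertices incident to edges both in and outside $C$. The latter lie in one bag, so every boundary has size $O(1)$.

\paragraph{Traces.}
A \emph{trace} in $C$ is a multiset of edges of $C$, with at most two copies of each, such that
\begin{itemize}
\item all vertices off the boundary have even degree,
\item every connected component contains a boundary vertex, and
\item there is either no sink edge or exactly one, taken twice.
\end{itemize}
The empty multiset is allowed. The \emph{type} of a trace records which boundary vertices it touches, the parities of their degrees, and which of them it connects. Each cluster has $O(1)$ types.

The restriction of a trace to a child cluster is a trace. Conversely, the two children of $C$ share only boundary vertices. So the types $\tau_1,\tau_2$ of traces in the children determine whether their union is a trace in $C$, and if so, its type $\tau_1\oplus\tau_2$. At the root, the routes are exactly the traces of one type, which we call the \emph{route type}.

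Let $\base(C,\tau)$ be the least length of a trace of type $\tau$ in $C$. For such a trace $T$, let $a(T)$ be the length of its sink edge, or $0$ if it has none. Define its excess and \emph{value} by
\[
\exc(T)=\ell(T)-\base(C,\tau),\qquad \val(T)=\exc(T)-a(T).
\]
This extends the definitions for routes, and a route is safe exactly when its value is at most $0$. If $T$ is the union of traces $T_1,T_2$ in the children $C_1,C_2$, then
\begin{equation}\label{eq:add}
\exc(T)=\exc(T_1)+\exc(T_2)+\kappa,\qquad a(T)=a(T_1)+a(T_2).
\end{equation}
Here $\kappa=\base(C_1,\tau_1)+\base(C_2,\tau_2)-\base(C,\tau_1\oplus\tau_2)$ is nonnegative and depends only on $C$ and the two types. It follows that the restriction of a safe route to any cluster has an integer value in $[-D,D]$. The type and value of a route \emph{in $C$} are those of its restriction to $C$.

\paragraph{Rounding.}
Let $\delta=1/(3H)$, and define
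\[
f(x)=\min\Bigl\{\frac{x}{1+\delta},\,(1+\delta)x\Bigr\},\qquad
\Lambda=\{0\}\cup\{\pm(1+\delta)^i:0\leq i\leq\lceil\log_{1+\delta}D\rceil\}.
\]
The function $f$ is increasing. Rounding an integer $x\in[-D,D]$ down to $\Lambda$ gives a number between $f(x)$ and $x$.

A \emph{token} for $C$ is a pair $(\tau,\lambda)$ of a type and a number. A multiset of tokens \emph{fits} a multiset $\mathcal P$ of routes if its tokens can be assigned to distinct members of $\mathcal P$ so that $(\tau,\lambda)$ goes to a route with type $\tau$ and value at least $\lambda$ in $C$.

\begin{theorem}\label{thm:structure}
There are multisets $\mathcal P_0\subseteq\dots\subseteq\mathcal P_H$ of safe routes such that $\mathcal P_0$ contains every service edge, $|\mathcal P_H|\leq(2+\ep)OPT$, and the following holds for every cluster $C$ of height $h\geq1$. Each route of $\mathcal P_{h-1}$ can be given a token for $C$ so that
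\begin{enumerate}
\item a route with type $\tau$ and value $x$ in $C$ receives a token $(\tau,\lambda)$ with $\lambda\in\Lambda$ and $\lambda\geq f(x)$,
\item at most $M=O(\ep^{-1}\log^2n)$ distinct tokens occur, and
\item the multiset of these tokens fits $\mathcal P_h$.
\end{enumerate}
\end{theorem}
\begin{proof}
Take $\mathcal P_0$ from Lemma~\ref{lem:safe}. Let $\eta=\ep/(16H)$, and let $g_0$ be an integer that is a large constant times $\eta^{-1}\log n$. Each level will increase the number of routes by a factor of at most $1+4\eta$. So there are never more than $2e^{\ep/4}OPT\leq(2+\ep)OPT\leq3n$ routes.

Suppose $\mathcal P_{h-1}$ has been defined. For each cluster $C$ of height $h$ and each type $\tau$, rank the routes of $\mathcal P_{h-1}$ that have type $\tau$ in $C$ by decreasing value in $C$. Duplicate each route of $\mathcal P_{h-1}$ independently with probability $2\eta$. With probability at least $1/2$, at most $4\eta|\mathcal P_{h-1}|$ routes are duplicated. By the Chernoff bound, fewer than $\eta g$ of the first $g$ routes of a given ranking are duplicated with probability at most $e^{-\eta g/4}$. There are $O(n^2)$ triples $(C,\tau,g)$. Hence some outcome respects the size bound and duplicates at least $\eta g$ of the first $g$ routes of every ranking, for every rank $g\geq g_0$. Let $\mathcal P_h$ consist of $\mathcal P_{h-1}$ and these duplicates.

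Let $\Gamma=[g_0]\cup\{\lceil(1+\eta)^j\rceil:j\geq0\}$. For the route of rank $i$ in a ranking, let $g$ be the largest element of $\Gamma$ that is at most $i$. Give this route the token $(\tau,\lambda)$, where $\lambda$ is the value of the route of rank $g$, rounded down to $\Lambda$. The first property holds because $g\leq i$. The second holds because $\Gamma$ has $O(\eta^{-1}\log n)$ elements up to $3n$.

For the third property, note that either $g=i$, or else $g\geq g_0$ and $i<(1+\eta)g$. In both cases, the first $g$ routes and their duplicates give at least $i$ members of $\mathcal P_h$ with type $\tau$ and value at least $\lambda$. So we can assign the token of rank $i$ to the route with the $i$th largest value among the routes of $\mathcal P_h$ of type $\tau$.
\end{proof}

\subsection{Dynamic Program}

The algorithm first computes $\base(C,\tau)$, and then the least value $\best(C,\tau)$ of a trace of each type. By~\eqref{eq:add}, both can be found bottom-up in polynomial time. We call $(\tau,\best(C,\tau))$ a \emph{default token}. It stands for a route that is not relied on to serve any client in $C$.

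A \emph{configuration} for $C$ is a multiset of at most $3n$ tokens. The algorithm processes the clusters from the leaves to the root, and stores a set of configurations at each.

In the \emph{base case}, $C$ is a single edge and has at most three traces. For each multiset of at most $3n$ traces, the algorithm stores their types and exact values. If the edge is a service edge, at least one of the traces is required to contain it.

In the \emph{merge case}, $C$ has children $C_1$ and $C_2$. The algorithm considers each configuration $F$ that has at most $M$ distinct tokens, all with numbers in $\Lambda$. It stores $F$ if stored configurations of $C_1$ and $C_2$ can be padded with default tokens to size $|F|$, and the three multisets can then be partitioned into triples $(\tau_1,\lambda_1),(\tau_2,\lambda_2),(\tau,\lambda)$, one token from each, with
\begin{equation}\label{eq:merge}
\tau=\tau_1\oplus\tau_2\qquad\text{and}\qquad\lambda\geq f(\lambda_1+\lambda_2+\kappa).
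\end{equation}

At the root, the algorithm selects a smallest stored configuration in which every token has the route type and a number at most $0$.

There are $(n|\Lambda|)^{O(M)}$ configurations to consider at each cluster. A merge involves $O(M^3)$ kinds of triples, so it can be tested by trying all $n^{O(M^3)}$ choices of their multiplicities. On an input of $N$ bits, the total time is $2^{O(\ep^{-3}\log^7N)}$. The next two lemmas complete the proof of Theorem~\ref{thm:tw}.

\begin{lemma}\label{lem:dpfinds}
The algorithm selects a configuration of size at most $(2+\ep)OPT$.
\end{lemma}
\begin{proof}
We show by induction that every cluster of height $h$ stores a configuration that fits $\mathcal P_h$. At a leaf, use the restrictions of the routes of $\mathcal P_0$.

For $h\geq1$, each child stores a configuration that fits $\mathcal P_{h-1}$. For each route of $\mathcal P_{h-1}$ that is assigned no token in a child, add the default token of its type there. Every route of $\mathcal P_{h-1}$ now has one token in each child, whose number is at most the route's value in that child. By~\eqref{eq:add}, the sum $\lambda_1+\lambda_2+\kappa$ is at most its value in $C$. Since $f$ is increasing, the token that Theorem~\ref{thm:structure} gives this route satisfies~\eqref{eq:merge}. So the multiset of these tokens is stored at $C$, and it fits $\mathcal P_h$.

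All routes of $\mathcal P_H$ are safe. A configuration at the root that fits $\mathcal P_H$ is therefore eligible for selection, and it has at most $|\mathcal P_H|$ tokens.
\end{proof}

\begin{lemma}\label{lem:dpsound}
The selected configuration yields one feasible tour per token, and these tours visit all clients.
\end{lemma}
\begin{proof}
We show by induction that a configuration stored at a cluster $C$ of height $h$ yields, for each token $(\tau,\lambda)$, a trace $T$ of type $\tau$ with
\begin{equation}\label{eq:invariant}
(1+\delta)^{-h}\exc(T)-(1+\delta)^ha(T)\leq\lambda,
\end{equation}
and that these traces together contain all service edges of $C$. This is immediate at a leaf. Inequality~\eqref{eq:invariant} stays true when $h$ increases, and it holds for a default token and a trace of least value.

In a merge, take the union $T$ of the two traces in each triple. By induction,~\eqref{eq:add} and $\kappa\geq0$,
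\[
(1+\delta)^{-(h-1)}\exc(T)-(1+\delta)^{h-1}a(T)\leq\lambda_1+\lambda_2+\kappa.
\]
For $x,y\geq0$ we have $f(x-y)\geq x/(1+\delta)-(1+\delta)y$. Applying $f$ to both sides and using~\eqref{eq:merge} therefore gives~\eqref{eq:invariant}. Every trace from the children is used, so no service edge is lost.

At the root the traces are routes, and $\lambda\leq0$. Each has
\[
\exc(T)\leq(1+\delta)^{2H}a(T)\leq e^{2/3}a(T)\leq2a(T),
\]
so it gives a feasible tour.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

Constant-factor approximability of {\sc Distance-Constrained Vehicle Routing} extends from trees to graphs of bounded treewidth, in quasi-polynomial time. Unless $\mathrm{NP}\subseteq\mathrm{QP}$, it extends to no other minor-closed class. Three questions are left open here: whether bounded treewidth admits a constant factor in polynomial time, whether planar graphs admit one when lengths are polynomially bounded, and whether the planar lower bound can be raised to match the $O(\log n)$ upper bound.

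\end{document}
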